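\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.4cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\sm}{\mathrm{sm}}

\title{Calabi--Yau Degenerations That Periods Do Not Detect}
\author{Claude}
\date{Autonomous unpublished manuscript}

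\begin{document}
\maketitle

\begin{abstract}
When a K3 surface acquires canonical singularities, or a Calabi--Yau manifold acquires a node, the singularity shows in the periods: the limit Hodge structure has extra Hodge tensors, and the holomorphic volume form has a nonzero period on a vanishing cycle. We prove that both phenomena fail for Calabi--Yau manifolds in general, in every dimension $n\geq5$. We construct a locally complete family of simply connected Calabi--Yau $n$-folds whose singular members have terminal singularities and no smooth Calabi--Yau birational model. The variation of Hodge structure extends across these members, and its restriction to them has the same monodromy group and the same generic Mumford--Tate group as the whole family. The volume form has period zero on every vanishing cycle, and the volumes of special Lagrangian submanifolds stay bounded away from zero as the singularity forms.

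The construction uses a Fano fivefold whose dual variety is not a hypersurface. For its degeneration to a cone, the nearby cycles are the intersection complex of the cone, and the discriminant of a sufficiently ample linear system specializes without acquiring a new component. Dimensions $3$ and $4$ remain open.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper studies whether the periods of a family of Calabi--Yau manifolds can tell which of its limits are singular. We work over $\C$. A \emph{Calabi--Yau manifold} is a simply connected smooth projective variety $X$ with trivial canonical bundle and $H^i(X,\Oc_X)=0$ for $0<i<\dim X$. Cohomology has rational coefficients unless indicated otherwise.

The question is explained in \S\ref{subsection:motivation} and answered, in dimensions at least five, by Theorems~\ref{theorem:main} and~\ref{theorem:periods}.

\subsection{Motivation: Singularities and Hodge Loci}
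\label{subsection:motivation}

Suppose that Calabi--Yau manifolds $X_t$ of dimension $n$ degenerate to a variety $X_0$ with canonical singularities and trivial canonical bundle. These are the degenerations at finite Weil--Petersson distance considered by Wang~\cite{Wang}. The monodromy may be trivial, so any information about the singularities of $X_0$ has to be read from the Hodge structures themselves.

In the classical cases this can be done. A polarized K3 surface with canonical singularities is singular exactly when its period point is orthogonal to a $(-2)$-class in the primitive lattice. Smooth cubic fourfolds are likewise cut out of their period space by removing two Hodge divisors~\cite{Laza,Looijenga}. For a node in any dimension, the volume form has a nonzero period on the vanishing sphere. Hein and Sun represent this sphere by a special Lagrangian of small volume~\cite{HeinSun}, in accordance with Strominger's description of conifold points by states that become massless~\cite{Strominger}. Periods over vanishing cycles are also the main tool in the rigidity criterion of Sun--Yu--Zuo~\cite{SYZ} and in Wuebben's obstruction to smoothing threefolds with del Pezzo cone points~\cite{Wuebben}.

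These results lead to the following question, for which we know no formal statement in the literature. A \emph{vanishing cycle} is an element of the kernel of $H_n(X_t)\to H_n(X_0)$.

\begin{question}
\label{question:main}
Suppose that $X_0$ is not birational to a smooth projective variety with trivial canonical bundle.
\begin{enumerate}
\item Must the limit of $H^n(X_t)$ have a smaller Mumford--Tate group than the very general deformation of $X_t$? That is, are such limits confined to Hodge loci?
\item Must the holomorphic volume form of $X_t$ have a nonzero period on some vanishing cycle?
\item Must $X_t$, with its Ricci-flat metric, contain special Lagrangian submanifolds whose volumes tend to zero with $t$?
\end{enumerate}
\end{question}

\subsection{Main Results}

All three answers are negative for $n\geq5$, and a single family shows this.

\begin{theorem}[A Hodge generic singular locus; Propositions~\ref{proposition:smooth}, \ref{proposition:singular} and~\ref{proposition:no_model}, Corollaries~\ref{corollary:extension} and~\ref{corollary:mt}]
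\label{theorem:main}
Let $n\geq5$. There are a vector space $\Phi$, a Zariski open subset $B\subseteq\A^1\times\Phi$ with
\[
B_0\coloneqq B\cap(\{0\}\times\Phi)\neq\varnothing,
\]
and a flat projective morphism $\pi:\Xc\to B$ of relative dimension $n$, with trivial relative dualizing sheaf, for which the following hold.
\begin{enumerate}
\item For $b\notin B_0$, the fibre $X_b$ is a Calabi--Yau manifold, and the Kodaira--Spencer map at $b$ is surjective.
\item For $b\in B_0$, the fibre $X_b$ has Gorenstein terminal singularities along a nonempty locus of dimension $n-5$. It is not birational to any smooth projective variety with trivial canonical bundle.
\item The variation of Hodge structure $R^n\pi_*\Q$ on $B\setminus B_0$ extends to $B$. Its stalk at $b\in B_0$ is the intersection cohomology group $IH^n(X_b)$.
\item The map $\pi_1(B_0)\to\pi_1(B)$ is surjective. The extended variation has the same monodromy group and the same generic Mumford--Tate group on $B_0$ as on $B$.
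\end{enumerate}
\end{theorem}

Fix $(0,F)\in B_0$ and, for small $t$, write $X_t\coloneqq X_{(t,F)}$. For $t\neq0$, let $\Omega_t$ be a holomorphic volume form on $X_t$, and let $g_t$ be the Ricci-flat K\"ahler metric in the class of a fixed relatively ample line bundle.

\begin{theorem}[No vanishing periods; \S\ref{subsection:periods}]
\label{theorem:periods}
For all sufficiently small $t\neq0$, the following hold.
\begin{enumerate}
\item Every vanishing cycle $\gamma\in H_n(X_t)$ satisfies $\int_\gamma\Omega_t=0$. If $n=5$, there is no nonzero vanishing cycle.
\item There is a constant $c>0$, independent of $t$, such that every smooth integral $n$-cycle $L$ in $X_t$ with $\int_L\Omega_t\neq0$ has $g_t$-volume at least $c$. This applies in particular to every compact special Lagrangian submanifold.
\end{enumerate}
\end{theorem}

For $n=5$, the smooth members are double covers of a hyperplane section of $\operatorname{Gr}(2,5)$, branched along an octic section. Each singular member has two singular points, both cones over the quintic del Pezzo fourfold.

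\subsection{Earlier Work and the Remaining Dimensions}

Degenerations with trivial monodromy and no smooth filling are well known. Friedman found them for quintic surfaces~\cite{Friedman}, Voisin for Lefschetz degenerations in even dimension~\cite{Voisin}, and Wang~\cite{Wang} and Cynk--van Straten~\cite{CvS2} for Calabi--Yau threefolds. In these examples the singularities contribute a summand to the limit Hodge structure, so the periods still detect them. For hypersurfaces, Park shows that the period map on the GIT quotient extends to the period space only at smooth or ADE members~\cite[\S1]{Park}. For hyper-K\"ahler manifolds, finite monodromy already gives a smooth filling after base change and birational modification~\cite{KLSV}.

Singularities with no rational vanishing homology also occur, for instance Wahl's cyclic quotient surface singularities~\cite{Wahl}. These are not Gorenstein, so they cannot lie on $X_0$ when $K_{X_0}$ is trivial. On the other hand, an isolated complete intersection singularity always has vanishing homology in the middle degree.

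We avoid both restrictions by combining two known ingredients. The first is the degeneration of a variety to the cone over a hyperplane section, as in Pinkham~\cite{Pinkham}. The second is the geometry of varieties with small dual variety~\cite{Ein}. The complement of a hyperplane section in such a variety is subcritical, as observed by Biran and Jerby~\cite{BiranJerby}; Lemma~\ref{lemma:complement} is the topological part of their observation in our case.

Our answer to Question~\ref{question:main} is incomplete: the construction starts from a fivefold, and we prove nothing in dimensions $3$ and $4$.

\subsection{Plan of Paper}

\begin{itemize}
\item \S\ref{section:ambient} degenerates a Fano fivefold to a cone and computes the nearby cycles.
\item \S\ref{section:family} defines the Calabi--Yau family and describes its smooth and singular fibres.
\item \S\ref{section:periods} extends the variation of Hodge structure and proves Theorem~\ref{theorem:periods}.
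\item \S\ref{section:monodromy} compares the monodromy of the smooth and singular members, completing the proof of Theorem~\ref{theorem:main}.
\end{itemize}

\section{The Ambient Degeneration}
\label{section:ambient}

This section contains the local geometry behind the construction.
\begin{itemize}
\item \S\ref{subsection:pencil} produces a pencil of hyperplane sections with no singular member.
\item \S\ref{subsection:cone} uses it to identify the nearby cycles of the degeneration to a cone.
\end{itemize}

\subsection{A Pencil without Singular Members}
\label{subsection:pencil}

Let $U=\C^5$, and let $G=\operatorname{Gr}(2,U)\subset\PP^9$ be the Pl\"ucker embedding. Thus $G$ is arithmetically Gorenstein of dimension $6$, with $\omega_G=\Oc(-5)$. A nonzero linear form $\ell\in\bigwedge^2U^*$ has rank $2$ or $4$, and its hyperplane is tangent to $G$ exactly when the rank is $2$.

The forms of rank $2$ make up a sixfold in $\PP(\bigwedge^2U^*)\simeq\PP^9$, which a general plane misses. Fix a basis $\ell_0,\ell_1,\ell_2$ for the vector space underlying such a plane. Every subspace of its span cuts $G$ transversally, since a failure of transversality would give a tangent hyperplane in the span. Set
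\[
M\coloneqq G\cap\{\ell_0=0\}\subset\PP^8,
\qquad
D\coloneqq M\cap\{\ell_1=0\},
\qquad
W\coloneqq M\setminus D.
\]
Then $M$ and $D$ are smooth of dimensions $5$ and $4$, with $\omega_M=\Oc(-4)$ and $\omega_D=\Oc(-3)$. By the Lefschetz theorem, both are simply connected with Picard group $\Z\cdot\Oc(1)$.

\begin{lemma}
\label{lemma:complement}
One has $H^q(W)=0$ for $q=1$ and for all $q\geq5$.
\end{lemma}

\begin{proof}
All members of the pencil on $M$ spanned by $\ell_1$ and $\ell_2$ are smooth, and so is its base locus $V$. Hence $\operatorname{Bl}_VM\to\PP^1$ is smooth and proper, as is its restriction to the exceptional divisor $V\times\PP^1$. By Ehresmann's theorem for pairs,
\[
\ell_2/\ell_1:W\longrightarrow\C
\]
is a locally trivial fibration. Its fibres are smooth affine fourfolds, so $W$ has the homotopy type of a CW complex of dimension at most $4$.

The vanishing of $H^1(W)$ follows from the Gysin sequence, because $H^1(M)=0$ and $H^0(D)\to H^2(M)$ is injective.
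\end{proof}

\begin{lemma}
\label{lemma:M}
The cohomology of $M$ is entirely of type $(p,p)$, and $H^1(M,T_M)=0$.
\end{lemma}

\begin{proof}
Outside degree $5$, the first assertion follows from the Lefschetz theorem and duality. In the exact sequence
\[
H^3(D)\longrightarrow H^5(M)\longrightarrow H^5(W),
\]
the first term equals $H^3(G)=0$, and the last vanishes by Lemma~\ref{lemma:complement}.

For the second assertion, $H^1(G,T_G)=0$ by Bott's theorem, and
\[
H^2(G,T_G(-1))=H^2(G,\Omega_G^5(4))=0
\]
by Nakano vanishing. Thus $H^1(M,T_G|_M)=0$. The forms of rank $4$ are an open $\operatorname{GL}(U)$-orbit, so $H^0(G,T_G)$ surjects onto $H^0(M,\Oc(1))=\bigwedge^2U^*/\C\ell_0$. The normal bundle sequence of $M\subset G$ now gives $H^1(M,T_M)=0$.
\end{proof}

\subsection{Degeneration to a Cone}
\label{subsection:cone}

Let $\overline M\subset\PP^9$ be the projective cone over $M\subset\PP^8$, with new coordinate $w$ and vertex $o$. Define
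\[
\Yc\coloneqq\{\ell_1=tw\}\subset\overline M\times\A^1_t,
\]
and write $Y_t$ for the fibres over $\A^1$. For $t\neq0$, projection from $o$ identifies $Y_t$ with $M$. The fibre $Y_0$ is the projective cone over $D$, and is normal and Gorenstein. By adjunction, $\omega_{\Yc/\A^1}=\Oc(-4)$.

The chart $w=1$ of $\Yc$ is the affine cone $\widehat M\subset\C^9$, on which $t=\ell_1$. Since $D$ is smooth, the morphism $\Yc\to\A^1$ is smooth away from the point $o\in Y_0$.

\begin{fact}[{Nearby cycles; see \cite[\S\S4.2 and~5.2]{Dimca}}]
\label{fact:nearby}
Let $\mathcal Z$ be a variety that is flat over a disc and smooth of relative dimension $m$ over the punctured disc. Let $\psi_{\mathcal Z}$ be the nearby cycle complex of $\Q$ on the central fibre $Z_0$.

Then $\psi_{\mathcal Z}[m]$ is perverse and Verdier self-dual. The stalks of $\psi_{\mathcal Z}$ compute the cohomology of the Milnor fibres, and its formation commutes with smooth pullback. If $\mathcal Z$ is proper over the disc, then
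\[
\mathbb H^i(Z_0,\psi_{\mathcal Z})\simeq H^i(Z_t),
\]
compatibly with monodromy.
\end{fact}

\begin{proposition}
\label{proposition:ambient_ic}
The stalk of $\psi_{\Yc}$ at $o$ has cohomology $H^*(W)$, and
\[
\psi_{\Yc}[5]\simeq\IC_{Y_0}.
\]
\end{proposition}

\begin{proof}
The Milnor fibre at $o$ is
\[
\{x\in\widehat M\mid\ell_1(x)=\eta,\ |x|<\epsilon\},
\qquad0<\eta\ll\epsilon.
\]
Rescaling identifies it with the intersection of $\{\ell_1=1\}\simeq W$ and a large ball. It therefore has the homotopy type of $W$.

The perverse sheaf $\psi_{\Yc}[5]$ equals $\Q[5]$ away from $o$. By Lemma~\ref{lemma:complement}, its stalk at $o$ lies in strictly negative degrees. By self-duality, its costalk lies in strictly positive degrees. These properties characterize the intersection complex.
\end{proof}

\section{The Calabi--Yau Family}
\label{section:family}

We now pass to double covers.
\begin{itemize}
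\item \S\ref{subsection:construction} defines the family.
\item \S\ref{subsection:smooth} and \S\ref{subsection:singular} prove parts (1) and (2) of Theorem~\ref{theorem:main}.
\end{itemize}

\subsection{Construction}
\label{subsection:construction}

Put $r\coloneqq n-5\geq0$, and set
\[
P_t\coloneqq Y_t\times\PP^r,
\qquad
\Phi\coloneqq H^0\bigl(\PP^9\times\PP^r,\Oc(8,2r+2)\bigr).
\]
The singular locus of $P_0$ is $\{o\}\times\PP^r$. A \emph{singular point} of $F\in\Phi$ on a smooth subvariety is a point at which the restriction of $F$ vanishes together with its differential. When $r=0$, having no singular point on $\{o\}\times\PP^r$ means that $F(o)\neq0$.

\begin{definition}
Let $B\subset\A^1\times\Phi$ consist of the pairs $(t,F)$ such that $F$ has no singular point on $P_t^{\sm}$ and, if $t=0$, none on $\{o\}\times\PP^r$. For $(t,F)\in B$, let
\[
X_{(t,F)}\coloneqq\{y^2=F\}\longrightarrow P_t
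\]
be the double cover in the total space of $\Oc(4,r+1)$. These covers form the family $\pi:\Xc\to B$. Write $B^*\coloneqq B\setminus B_0$.
\end{definition}

The constructible set $B$ is open. Indeed, suppose that $(t_i,F_i)\to(t,F)$ and that $p_i\to p$, where $p_i$ is a singular point of $F_i$ of one of the two kinds above. If $p\in P_t^{\sm}$, then $p$ is a singular point of $F$ on $P_t^{\sm}$, since the ambient family is smooth there. Otherwise $p\in\{o\}\times\PP^r$, and both $F$ and its derivatives along $\PP^r$ vanish at $p$.

By Bertini's theorem, $B_0$ is nonempty. The morphism $\pi$ is flat and projective. Its relative dualizing sheaf is trivial because $\omega_{P_t}=\Oc(-4,-r-1)$.

A superscript $-$ denotes the part of a cohomology group on which the covering involution acts by $-1$. We use the following standard observation twice.

\begin{lemma}
\label{lemma:anti}
Let $X\to P$ be a double cover of a smooth projective variety of dimension $m$, branched along a smooth ample divisor $Z$. Then $H^i(X)^-=0$ for $i\neq m$.
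\end{lemma}

\begin{proof}
Let $\mathcal E$ be the sign local system on $P\setminus Z$. Its monodromy around $Z$ is $-1$, so
\[
H^i(X)^-=H^i_c(P\setminus Z,\mathcal E)=H^i(P\setminus Z,\mathcal E).
\]
Since $P\setminus Z$ is smooth and affine, the middle group vanishes for $i<m$ and the last for $i>m$.
\end{proof}

\subsection{The Smooth Fibres}
\label{subsection:smooth}

\begin{proposition}
\label{proposition:smooth}
For $b\in B^*$, the fibre $X=X_b$ is a Calabi--Yau manifold, and the Kodaira--Spencer map at $b$ is surjective.
\end{proposition}

\begin{proof}
Write $P=M\times\PP^r$, and let $Z\subset P$ be the branch divisor. The direct image of $\Oc_X$ is $\Oc_P\oplus\omega_P$, so $H^i(X,\Oc_X)=0$ for $0<i<n$. Since $Z$ is ample in both $X$ and $P$, one has $\pi_1(X)\simeq\pi_1(Z)\simeq\pi_1(P)=1$.

The tangent sheaf of a double cover decomposes as in~\cite{CvS1}, giving
\[
H^1(X,T_X)\simeq H^1\bigl(P,T_P(-\log Z)\bigr)\oplus H^1(P,T_P\otimes\omega_P).
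\]
The second summand is $H^1(P,\Omega_P^{n-1})$, which vanishes by Lemma~\ref{lemma:M}. That lemma also gives $H^1(P,T_P)=0$. Hence the first summand is a quotient of $H^0(Z,\Oc_Z(Z))$, and all its elements arise by moving $Z$. Finally, $\Phi$ surjects onto $H^0(Z,\Oc_Z(Z))$, because $M$ is projectively normal and $H^1(P,\Oc_P)=0$.
\end{proof}

\subsection{The Singular Fibres}
\label{subsection:singular}

Fix $(0,F)\in B_0$ and a small disc $\Delta\subset\A^1$ about $0$ with $\Delta\times\{F\}\subset B$. Let $\Xc_\Delta\to\Delta$ be the restricted family, with fibres $X_t$. Let $S\subset X_0$ be the preimage of $\{o\}\times\PP^r$. It is a smooth double cover of $\PP^r$; for $r=0$ it consists of two points.

\begin{proposition}
\label{proposition:singular}
The projection $\Xc_\Delta\to\Yc$ is smooth along $S$, and $\Xc_\Delta\to\Delta$ is smooth away from $S$. The variety $X_0$ has singular locus $S$, and is Gorenstein, terminal and $\Q$-factorial.
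\end{proposition}

\begin{proof}
At a point of $S$, either $y\neq0$ or $F$ has a nonzero derivative along $\PP^r$. The Jacobian criterion therefore gives the first assertion. The second follows from the definition of $B$. In particular, near $S$ the variety $X_0$ is smooth over the affine cone on $D$. It is thus Gorenstein, with singular locus $S$.

The blow-up $\beta:\widetilde X\to X_0$ of $S$ is a resolution. Over each connected component of $S$ lies an exceptional divisor $E_j$. It is a $D$-bundle, and $\Oc(E_j)$ restricts to $\Oc_D(-1)$ on its fibres. As $\omega_D=\Oc(-3)$, adjunction gives
\[
K_{\widetilde X}=\beta^*K_{X_0}+2\sum_jE_j.
\]
Hence $X_0$ is terminal, and $-K_{\widetilde X}$ is $\beta$-ample.

Let $A$ be a Weil divisor on $X_0$, with strict transform $\widetilde A$. Since $\operatorname{Pic}(D)=\Z\cdot\Oc(1)$, there are integers $a_j$ such that $\widetilde A+\sum a_jE_j$ is numerically trivial over $X_0$. By the relative basepoint-free theorem~\cite[Theorem~3.24]{KM}, a positive multiple of this divisor is pulled back from a Cartier divisor on $X_0$. Pushing forward shows that $A$ is $\Q$-Cartier.
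\end{proof}

Combining the first assertion with Fact~\ref{fact:nearby} and Proposition~\ref{proposition:ambient_ic} computes the nearby cycles of the Calabi--Yau family.

\begin{corollary}
\label{corollary:nearby}
Put $\psi\coloneqq\psi_{\Xc_\Delta}$. Then $\psi[n]\simeq\IC_{X_0}$. The restriction of $\mathcal H^q(\psi)$ to $S$ is the constant sheaf $H^q(W)$, and the covering involution acts trivially on these coefficients.
\qed
\end{corollary}

\begin{proposition}
\label{proposition:no_model}
The variety $X_0$ is not birational to a smooth projective variety with trivial canonical bundle.
\end{proposition}

\begin{proof}
The variety $W$ is connected and has $H^1(W)=0$. Hence $\mathcal H^0(\psi)=\Q$ and $\mathcal H^1(\psi)=0$, so that $H^2(X_0)\to H^2(X_t)$ is injective. By Lemma~\ref{lemma:anti}, the target is $H^2(M\times\PP^r)$. Every divisor on $X_0$ is therefore numerically equivalent to $aH_1+bH_2$, where $H_1$ and $H_2$ are the pullbacks of the hyperplane classes of $Y_0$ and $\PP^r$. If $r=0$, the term $bH_2$ is absent.

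We claim that every big divisor on $X_0$ is ample. This is clear if $r=0$. If $r\geq1$, intersecting a big divisor with the products of nef classes $H_1^4H_2^r$ and $H_1^5H_2^{r-1}$ gives $a\geq0$ and $b\geq0$. Neither $H_1$ nor $H_2$ is big, so $a,b>0$. The divisor is then ample, because $X_0\to P_0$ is finite.

Suppose that $X'$ is smooth, projective and birational to $X_0$, with trivial canonical bundle. Both varieties are terminal with nef canonical class, so they are isomorphic in codimension one~\cite[\S3.8]{KM}. The strict transform of an ample divisor on $X'$ is a big $\Q$-Cartier divisor on $X_0$, hence ample. The two divisors have the same section ring. It follows that $X'\simeq X_0$, which is impossible since $X_0$ is singular.
\end{proof}

\section{Nearby Cycles and Periods}
\label{section:periods}

This section draws two consequences from Corollary~\ref{corollary:nearby}.
\begin{itemize}
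\item \S\ref{subsection:extension} extends the variation of Hodge structure across $B_0$.
\item \S\ref{subsection:periods} represents the varying cohomology by forms supported away from the singularities.
\end{itemize}

\subsection{Extension of the Variation}
\label{subsection:extension}

\begin{fact}[{\cite[Theorem~9.5]{Griffiths}; \cite[Theorem~7.22]{Schmid}}]
\label{fact:hodge}
Let $\mathbb V$ be a polarized integral variation of Hodge structure on a smooth connected quasi-projective variety.
\begin{enumerate}
\item The variation extends across any smooth boundary divisor around which its monodromy is trivial.
\item A global flat section of $\mathbb V$ that has type $(p,p)$ at one point has type $(p,p)$ everywhere.
\end{enumerate}
\end{fact}

On $B^*$, the involution splits $R^n\pi_*\Q$ into the constant variation $H^n(M\times\PP^r)$ and an anti-invariant part $\mathbb V$. By Lemma~\ref{lemma:anti}, the latter is primitive, and so is polarized by the cup product.

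\begin{corollary}
\label{corollary:extension}
The variation $R^n\pi_*\Q$ extends to $B$, with stalk $IH^n(X_b)$ at $b\in B_0$.
\end{corollary}

\begin{proof}
The monodromy automorphism of $\psi[n]\simeq\IC_{X_0}$ is the identity on the smooth locus. An endomorphism of an intersection complex is determined by its restriction to a dense open set, so this automorphism is the identity. By Fact~\ref{fact:nearby}, the monodromy of $R^n\pi_*\Q$ around $B_0$ is trivial, and $H^n(X_t)\simeq IH^n(X_0)$. Now apply Fact~\ref{fact:hodge}(1) to $\mathbb V$.
\end{proof}

\subsection{Periods and Special Lagrangians}
\label{subsection:periods}

Compact subsets of $X_0\setminus S$ deform into the nearby fibres. This gives a map
\[
H^n_c(X_0\setminus S)\longrightarrow H^n(X_t),
\]
which factors through $H^n(X_0)$ and preserves integral classes.

\begin{lemma}
\label{lemma:support}
The map $H^n_c(X_0\setminus S)^-\to H^n(X_t)^-$ is surjective.
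\end{lemma}

\begin{proof}
Consider the exact sequence
\[
H^n_c(X_0\setminus S)^-\longrightarrow\mathbb H^n(X_0,\psi)^-\longrightarrow\mathbb H^n(S,\psi|_S)^-.
\]
By Corollary~\ref{corollary:nearby}, the last group has a filtration by subquotients of
\[
H^p(S)^-\otimes H^q(W),\qquad p+q=n.
\]
The first factor vanishes unless $p=r$, by Lemma~\ref{lemma:anti} (or directly, if $r=0$). In that case $q=5$, and the second factor vanishes by Lemma~\ref{lemma:complement}.
\end{proof}

\begin{fact}[{\cite[Theorem~1.4]{RongZhang}}]
\label{fact:convergence}
Let $X_t$ be a projective smoothing of a normal variety $X_0$ with canonical singularities, and suppose that the relative canonical bundle is trivial. Let $g_t$ be the Ricci-flat K\"ahler metrics in the class of a relatively ample line bundle. Then, under a smooth family of embeddings $j_t:X_0^{\sm}\to X_t$, the metrics $j_t^*g_t$ converge smoothly on compact sets to a K\"ahler metric on $X_0^{\sm}$.
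\end{fact}

\begin{proof}[Proof of Theorem~\ref{theorem:periods}]
The form $\Omega_t$ is anti-invariant, since $M\times\PP^r$ has no holomorphic $n$-form. By Lemma~\ref{lemma:support}, its class comes from $H^n(X_0,\C)$, and so it annihilates the kernel of $H_n(X_t)\to H_n(X_0)$. If $n=5$, then $H^5(M)=0$ and all of $H^5(X_t)$ is anti-invariant. Thus $H^5(X_0)\to H^5(X_t)$ is surjective, and the kernel is zero. This proves (1).

For (2), use Lemma~\ref{lemma:support} to choose closed compactly supported $n$-forms $\alpha_1,\ldots,\alpha_m$ on $X_0\setminus S$ whose classes are integral and whose images span $H^n(X_t)^-$. Let $\alpha_{i,t}$ be the extension by zero of $(j_t)_*\alpha_i$. By Fact~\ref{fact:convergence}, the pointwise $g_t$-norms of these forms are bounded by a constant $C$ independent of $t$.

If $\int_L\Omega_t\neq0$, then some $\int_L\alpha_{i,t}$ is a nonzero integer. Therefore
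\[
1\leq\left|\int_L\alpha_{i,t}\right|\leq C\operatorname{Vol}_{g_t}(L),
\]
and we may take $c=1/C$. On a special Lagrangian submanifold, $\Omega_t$ restricts to a nonzero constant multiple of the volume form, so its period is nonzero.
\end{proof}

\section{Monodromy along the Singular Members}
\label{section:monodromy}

It remains to prove Theorem~\ref{theorem:main}(4).
\begin{itemize}
\item \S\ref{subsection:discriminant} shows that the discriminant of $\Phi$ on $P_t$ remains reduced at $t=0$. This is the second use of the pencil of \S\ref{subsection:pencil}.
\item \S\ref{subsection:pi1} deduces the comparison of fundamental groups and Mumford--Tate groups.
\end{itemize}

\subsection{Specialization of the Discriminant}
\label{subsection:discriminant}

The forms in $\Phi$ have degree at least $3$ on each factor of positive dimension. They therefore realize arbitrary $1$-jets at any two distinct points, and arbitrary $2$-jets at any one point.

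For $t\neq0$, let $\Sigma_t\subset\Phi$ be the set of forms with a singular point on $P_t$. By these jet conditions, it is an irreducible hypersurface whose general member has a single node. The automorphisms $w\mapsto\lambda w$ act linearly on $\Phi$ and permute the $P_t$, $t\neq0$, transitively. They give an isomorphism
\begin{equation}
\label{equation:product}
B^*\simeq\mathbb G_m\times(\Phi\setminus\Sigma_1)
\end{equation}
over $\mathbb G_m$.

Let $\delta(t,F)$ be a reduced equation for the closure of $\bigcup_{t\neq0}\{t\}\times\Sigma_t$ in $\A^1\times\Phi$. It is homogeneous in $F$, say of degree $N>0$. Put $\delta_t\coloneqq\delta(t,\cdot)$. Since $B$ is open, $\delta$ has no zero on $B$. In particular, $\delta_0\neq0$.

\begin{proposition}
\label{proposition:reduced}
The polynomial $\delta_0$ is squarefree.
\end{proposition}

\begin{proof}
Let $M^\vee\subset(\C^9)^*$ be the closed cone of linear forms that vanish on the tangent space to $\widehat M$ at some point other than $o$. Set
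\[
Q\coloneqq M^\vee+\C\ell_1.
\]
The pencil of \S\ref{subsection:pencil} has no singular member, so its span meets $M^\vee$ only in $0$. It follows that the projection $M^\vee\to(\C^9)^*/\C\ell_1$ is finite and that $\ell_2\notin Q$. Thus $Q$ is a proper closed subvariety of $(\C^9)^*$.

Near $\{o\}\times\PP^r$, use the chart $w=1$ with coordinates $(x,u)\in\C^9\times\PP^r$. Let $\Xi\subset\Phi$ be the set of forms having at least one of the following:
\begin{enumerate}
\item two distinct singular points on $P_0^{\sm}$;
\item a singular point on $P_0^{\sm}$ with degenerate Hessian;
\item a singular point on $P_0^{\sm}$ and a singular point on $\{o\}\times\PP^r$;
\item a singular point $(o,u)$ on $\{o\}\times\PP^r$ at which $d_xF(o,u)\in Q$.
\end{enumerate}
Once the points are fixed, these conditions have codimensions at least
\[
2n+2,\qquad n+2,\qquad n+r+2,\qquad r+2,
\]
respectively. The points themselves vary in dimensions $2n$, $n$, $n+r$ and $r$. Hence $\Xi$ has codimension at least $2$. It suffices to prove that $d\delta_0(F_0)\neq0$ for every zero $F_0\notin\Xi$ of $\delta_0$.

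\smallskip
\noindent\textbf{The form $F_0$ has a node.}
Choose $(t_i,F_i)\to(0,F_0)$ with $t_i\neq0$, and singular points $p_i$ of $F_i$ on $P_{t_i}$. We may assume that $p_i\to p\in P_0$.

Suppose that $p=(o,u)$. Then $p$ is a singular point of $F_0$ on $\{o\}\times\PP^r$. Write $p_i=(x_i,u_i)$. The form $d_xF_i(p_i)$ vanishes on
\[
T_{x_i}Y_{t_i}=T_{x_i}\widehat M\cap\ker\ell_1,
\]
and therefore lies in $Q$. Since $Q$ is closed, $d_xF_0(o,u)\in Q$. This is condition (4), contrary to $F_0\notin\Xi$.

Thus $p$ is a singular point of $F_0$ on $P_0^{\sm}$. By (1)--(3), it is a node, and $F_0$ has no other singular point on either $P_0^{\sm}$ or $\{o\}\times\PP^r$.

\smallskip
\noindent\textbf{The local equation.}
By the compactness argument of \S\ref{subsection:construction}, for $(t,F)$ near $(0,F_0)$ every singular point of $F$ on $P_t^{\sm}$ lies near $p$. Trivialize the line bundle near $p$. The implicit function theorem gives a unique critical point $p(t,F)$ of $F|_{P_t}$ near $p$, depending holomorphically on $(t,F)$. Set
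\[
\varphi(t,F)\coloneqq F\bigl(p(t,F)\bigr).
\]
The derivative of $\varphi$ at $(0,F_0)$ in a direction $F'\in\Phi$ is $F'(p)$, which is nonzero for suitable $F'$. Hence $\{\varphi=0\}$ is smooth and transverse to $\{t=0\}$.

This hypersurface agrees with $\{\delta=0\}$ away from $t=0$, and so agrees with it on a neighbourhood of $(0,F_0)$. Since $\delta$ is reduced, it is a unit multiple of $\varphi$ there. Consequently $d\delta_0(F_0)\neq0$.
\end{proof}

\subsection{Fundamental Groups and Hodge Tensors}
\label{subsection:pi1}

\begin{fact}[{Zariski; cf.~\cite[Lemma~1.5]{Nori}}]
\label{fact:zariski}
Let $f$ be a polynomial of degree $N$ on an affine space $\A$, and let $\Lambda\subset\A$ be a line on which $f$ has $N$ distinct zeros. Then
\[
\pi_1\bigl(\Lambda\cap\{f\neq0\}\bigr)\longrightarrow\pi_1\bigl(\{f\neq0\}\bigr)
\]
is surjective.
\end{fact}

We also use that removing a proper closed subvariety from a smooth connected variety induces a surjection on fundamental groups, and an isomorphism if the subvariety has codimension at least $2$.

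\begin{proposition}
\label{proposition:pi1}
The map $\pi_1(B_0)\to\pi_1(B)$ is surjective.
\end{proposition}

\begin{proof}
Set $B^+\coloneqq\{\delta\neq0\}$. The complement of $B$ in $B^+$ lies in a proper closed subset of $\{0\}\times\Phi$, so $\pi_1(B)\simeq\pi_1(B^+)$. Moreover, $\pi_1(B_0)$ surjects onto $\pi_1(\{\delta_0\neq0\})$. It is therefore enough to show that the latter group surjects onto $\pi_1(B^+)$.

By Proposition~\ref{proposition:reduced}, there is a line $\Lambda\subset\Phi$ on which $\delta_0$ has $N$ distinct zeros. Choose $F_*\in\Lambda$ with $\delta_0(F_*)\neq0$. Choose $\epsilon>0$ so small that, for $|t|\leq\epsilon$, the polynomial $\delta_t$ has $N$ distinct zeros on $\Lambda$ and $\delta_t(F_*)\neq0$. The punctured lines
\[
\Lambda_t\coloneqq\Lambda\cap\{\delta_t\neq0\}
\]
form a trivial fibration over the disc $|t|\leq\epsilon$, with section $F_*$. Hence $\pi_1(\Lambda_0)$ and $\pi_1(\Lambda_\epsilon)$ have the same image in $\pi_1(B^+)$, where base points are joined along this section.

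By \eqref{equation:product} and Fact~\ref{fact:zariski}, the group $\pi_1(B^*)$ is generated by the image of $\pi_1(\Lambda_\epsilon)$ together with the loop $\{|t|=\epsilon,\ F=F_*\}$. This loop bounds a disc in $B^+$. Since $\pi_1(B^*)\to\pi_1(B^+)$ is surjective, so is $\pi_1(\Lambda_0)\to\pi_1(B^+)$.
\end{proof}

\begin{corollary}
\label{corollary:mt}
The extended variation has the same monodromy group and the same generic Mumford--Tate group on $B_0$ as on $B$.
\end{corollary}

\begin{proof}
The assertion on monodromy is immediate from Proposition~\ref{proposition:pi1}. The invariant summand of the variation is constant and of Tate type, so it remains to treat $\mathbb V$.

Let $b$ be a very general point of $B_0$, and let $\tau$ be an integral Hodge class in a tensor construction on $\mathbb V_b$. By the choice of $b$, all translates of $\tau$ under $\pi_1(B_0)$ are Hodge classes. They have the same norm, and the polarization is definite on Hodge classes, so there are only finitely many of them.

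By Proposition~\ref{proposition:pi1}, the orbit of $\tau$ under $\pi_1(B)$ is also finite. Thus $\tau$ extends to a flat section on a connected finite \'etale cover of $B$. By Fact~\ref{fact:hodge}(2), this section is everywhere a Hodge class. The Hodge tensors at $b$ are therefore exactly the generic Hodge tensors on $B$, and these determine the Mumford--Tate group.
\end{proof}

This completes the proof of Theorem~\ref{theorem:main}. For very general $(0,F)\in B_0$, the degeneration $X_{(t,F)}$ gives a negative answer to all three parts of Question~\ref{question:main}.

\end{document}
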